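\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[text={160mm,220mm}]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbf D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\st}{\mathsf t}
\newcommand{\sd}{\mathsf d}
\newcommand{\sz}{\mathsf z}
\newcommand{\sg}{\mathsf g}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
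\newcommand{\bo}{\mathbf o}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\avg}{avg}

\title{Moderate Deviations and Fluctuations for Non-gradient Exclusion Processes out of Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the symmetric exclusion process with speed change on the discrete torus of side $N$, in any dimension $d$. The rates are arbitrary positive, local, translation invariant functions for which the Bernoulli measures are reversible. No gradient condition and no smallness is assumed. Starting from a local equilibrium with a smooth profile, we prove that the density field, centered at its mean, satisfies a moderate deviation principle at every scale $N^{d/2}\ll a_N\ll N^d$, and a central limit theorem at the scale $N^{d/2}$. Both follow from a quantitative super-exponential Boltzmann--Gibbs principle.
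\end{abstract}

\noindent{\bf Keywords:} exclusion process, non-gradient system, moderate deviation, non-equilibrium fluctuation, Boltzmann--Gibbs principle.

\section{Introduction}

The exclusion process with speed change is a standard microscopic model of nonlinear diffusion \cite{Spohn}. Particles move on a discrete torus, and the rate at which they cross a bond depends on the configuration near that bond. For generic rates the current is not the discrete gradient of a local function, and the model is called non-gradient. Its hydrodynamic limit was proved by Funaki, Uchiyama and Yau \cite{FUY} with the method of Varadhan \cite{Var}, and was made quantitative by Funaki, Gu and Wang \cite{FGW}. The hydrodynamic equation is
\begin{equation}\label{hydro}
\partial_t\rho_t=\nabla\cdot\big(\DD(\rho_t)\nabla\rho_t\big)\qquad\text{on }\T^d=\mathbb R^d/\mathbb Z^d .
\end{equation}
Equilibrium fluctuations were obtained in \cite{Fun} and large deviations in \cite{BFG}.

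Moderate deviations from hydrodynamics were first studied by Gao and Quastel \cite{GQ}, for the symmetric simple exclusion process (SSEP) in equilibrium. Xue and Zhao \cite{XZ} extended their result to the SSEP with a slow bond. Out of equilibrium, Xue \cite{Xue} treated the one dimensional SSEP. Zhao \cite{Zhao} treated the SSEP with a weakly interacting Glauber part, for $a_N\gg N^{d-1}$ when $d\ge3$, and identified the main obstacle as a super-exponential Boltzmann--Gibbs principle out of equilibrium. Further references, including work on lattice gases, can be found in \cite{Zhao2}.

Out of equilibrium, even the central limit theorem is a long-standing problem, see \cite[Conjecture II.3.6]{Spohn} and \cite[Chapter 11]{KL}. Beyond models with duality or a similar exact structure, it was proved by Chang and Yau \cite{CY} for the one dimensional Ginzburg--Landau model, by Jara and Menezes \cite{JM} for weakly asymmetric exclusion in $d\le3$, and recently by Landim and Sethuraman \cite{LS} for gradient exclusion processes in $d\le3$. The last paper lists $d\ge4$ and the non-gradient case as open. Here we prove both limit theorems for non-gradient models in every dimension.

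\medskip

We now introduce the model and the results. Let $\T_N=(\mathbb Z/N\mathbb Z)^d$. A bond is a pair $b=(x,y)$ with $y=x+e_a$ and $1\le a\le d$. Whenever a bond $b$ appears, $x$ and $y$ denote its endpoints, and $\xi_b=\xi\cdot e_a$ for $\xi\in\mathbb R^d$. For $\eta\in\{0,1\}^{\T_N}$, let $\eta^b$ be obtained by exchanging $\eta_x$ and $\eta_y$. Put
\[
\zeta_b=\eta_x-\eta_y,\qquad \partial_bF=F|_{\eta_x=0,\eta_y=1}-F|_{\eta_x=1,\eta_y=0}.
\]
Let $c_1,\dots,c_d$ be strictly positive local functions such that $c_a$ does not depend on $\eta_0,\eta_{e_a}$. Let $c_b=\tau_xc_a$, where $\tau_x$ is the translation. The process $\eta(t)$ has generator $N^2\cL$, where
\[
\cL F(\eta)=\sum_bc_b(\eta)\,[F(\eta^b)-F(\eta)]=\sum_bc_b\,\zeta_b\,\partial_bF .
\]
The Bernoulli product measures are reversible. We write $E_\rho$ for the expectation at density $\rho$, and $\chi(\rho)=\rho(1-\rho)$. The diffusion matrix is the symmetric matrix given by
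\begin{equation}\label{defD}
\xi\cdot\DD(\rho)\xi=\inf_{f\ \rm local}\ \sum_{a=1}^dE_\rho\Big[c_a\Big(\xi\cdot e_a+\partial_{(0,e_a)}\sum_w\tau_wf\Big)^2\Big].
\end{equation}
It is uniformly positive and extends to a $C^\infty$ function on $[0,1]$, see \cite{Ber} and \cite[Section 1]{FGW}.

Fix $T>0$ and a smooth profile $\rho_0:\T^d\to(0,1)$. The solution $\rho_t$ of \eqref{hydro} is smooth and stays between $\min\rho_0$ and $\max\rho_0$. Let $\nu_t$ be the product measure with densities $\rho_t(x/N)$. Let $\PP$ be the law of the process started from $\nu_0$, and $\EE$ the corresponding expectation. With $\la\eta,G\ra=\sum_x\eta_xG(x/N)$, define
\[
X_t(G)=\frac{\la\eta(t)-\EE\eta(t),G\ra}{N^{d/2}},\qquad \mu^N_t=\frac{N^{d/2}}{a_N}\,X_t,\qquad N^{d/2}\ll a_N\ll N^d .
\]
We regard $X$ and $\mu^N$ as random elements of the Skorohod space $D([0,T],\mathscr M)$, where $\mathscr M=H^{-\alpha}(\T^d)$ and $\alpha>d/2+6$.

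Let $\mathcal A_tG=\DD(\rho_t):\nabla^2G$. This is the adjoint of the linearization of \eqref{hydro}. For smooth $G$ on $[0,T]\times\T^d$, put
\begin{align*}
\ell_t(\mu,G)&=\mu_t(G_t)-\mu_0(G_0)-\int_0^t\mu_s\big((\partial_s+\mathcal A_s)G_s\big)\,ds,\\
\Sigma_t(G)&=2\int_0^t\!\int_{\T^d}\chi(\rho_s)\,\nabla G_s\cdot\DD(\rho_s)\nabla G_s\,du\,ds .
\end{align*}
The rate function is $I(\mu)=I_{ini}(\mu_0)+I_{dyn}(\mu)$, where the suprema below run over smooth functions:
\[
I_{ini}(\mu_0)=\sup_G\Big\{\mu_0(G)-\frac12\int_{\T^d}\chi(\rho_0)G^2du\Big\},\qquad
I_{dyn}(\mu)=\sup_G\Big\{\ell_T(\mu,G)-\frac12\Sigma_T(G)\Big\}.
\]

\begin{theorem}\label{mdp}
Let $d\ge1$ and $N^{d/2}\ll a_N\ll N^d$. For every closed set $\mathsf C$ and every open set $\mathsf O$ of $D([0,T],\mathscr M)$,
\[
\limsup_{N\to\infty}\frac{N^d}{a_N^2}\log\PP[\mu^N\in\mathsf C]\le-\inf_{\mathsf C}I,\qquad
\liminf_{N\to\infty}\frac{N^d}{a_N^2}\log\PP[\mu^N\in\mathsf O]\ge-\inf_{\mathsf O}I .
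\]
\end{theorem}

\begin{theorem}\label{clt}
For every $d\ge1$, the field $X$ converges in law in $D([0,T],\mathscr M)$ to the solution of
\[
\partial_tX=\mathcal A_t^*X+\nabla\cdot\big(\sqrt{2\chi(\rho_t)\DD(\rho_t)}\,\dot W\big).
\]
Here $\dot W$ is an $\mathbb R^d$-valued space-time white noise, and the initial value is an independent white noise of variance $\chi(\rho_0)$.
\end{theorem}

Both theorems follow from the next one, which is the Boltzmann--Gibbs principle. Write $\|G\|=\sup_t(\|G_t\|_{C^3}+\|\partial_tG_t\|_{C^3})$.

\begin{theorem}\label{bg}
There are $\gamma>0$, depending only on $d$ and the rates, a constant $C$, and martingales $M_t(G)$, linear in $G$ and starting from $0$, with the following properties. If $\|G\|\le1$, the jumps of $M(G)$ are at most $CN^{-(d+1)/2}$, and for $t\le T$ and $1\le h\le N^d$,
\begin{align}
\PP\Big[\,|\ell_t(X,G)-M_t(G)|>C\big(N^{-\gamma}\sqrt h+N^{-d/2}h\big)\Big]&\le2e^{1-h},\label{bg1}\\
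\PP\Big[\,|\la M(G)\ra_t-\Sigma_t(G)|>C\big(N^{-\gamma}+N^{-d/2}\sqrt h\big)\Big]&\le2e^{1-h}.\label{bg2}
\end{align}
\end{theorem}

\begin{remark}
We center at the exact mean. Already for the SSEP, $\EE\eta_x(t)-\rho_t(x/N)$ is in general of order $N^{-2}$, so one cannot center at $\rho_t$ in high dimension. By Lemma \ref{apriori}, the two centerings are equivalent in Theorem \ref{mdp} when $a_N\gg N^{d-\gamma}$. For gradient models in $d\le3$, the theorem of \cite{LS} is centered at $\rho_t$ and allows more general initial laws. Our rates are translation invariant, so the slow bond of \cite{XZ} is not a special case.
\end{remark}

{\bf Notation.} Constants $c,C$ do not depend on $N$ and may change from line to line, and $N$ is large. A quantity is \emph{negligible} if it is $O(N^{-J})$ for every $J$. Lattice distances are in the maximum norm, $\la v\ra=1+|v|$, and we omit integer parts. We write $D_zF=F|_{\eta_z=1}-F|_{\eta_z=0}$ and $D_A=\prod_{z\in A}D_z$. The real trigonometric basis of $L^2(\T^d)$ is $\{\theta_k\}_{k\in\mathbb Z^d}$. For an event $B$ of positive probability, we put
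\[
Q=\PP[\,\cdot\,|B],\qquad h_B=1-\log\PP[B].
\]
The laws of $\eta(t)$ under $\PP$ and $Q$ are $\PP_t$ and $Q_t$. Small exponents are chosen in the order $\epsilon_0,\gamma_0,\delta,\epsilon_1$.

\medskip

The paper is organized as follows. Section \ref{s2} uses Yau's relative entropy method \cite{Yau}, in the form of \cite{FUY,FGW}, to prove \eqref{bg1} for $h$ close to $N^d$. For smaller $h$ we need reference measures whose relative entropy is an arbitrarily small power of $N$. Product measures are not accurate enough for this. (Correlated reference measures were used in one dimension in \cite{BD}.)

Section \ref{s3} proves decay estimates for the derivatives of every order of the semigroup. They are inherited from independent particles through homogenization. This principle goes back to \cite{AL}, and related comparisons for the present model appear in \cite{FGW,GY}. Section \ref{s4} uses these estimates to solve the forward equation to very high order, on time intervals of length $N^{-2\delta}$, by weakly interacting Gibbs measures.

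In Section \ref{s5} we fit these measures to the process by correcting their low Fourier modes finitely many times, in the spirit of data assimilation \cite{AOT}. This avoids computing any correction to \eqref{hydro}, and yields Theorem \ref{bg}. Theorems \ref{mdp} and \ref{clt} are deduced in Section \ref{s6}. Two lemmas are proved in the appendix.

\section{Replacement Estimates}\label{s2}

We begin with some elementary facts. For a connected set $W$ of sites, let $\Pi_W$ be the average over all permutations $\pi$ of the coordinates in $W$. Each $\pi$ is a product of at most $|W|^2$ exchanges along bonds of $W$. Hence
\begin{equation}\label{tele}
F-\Pi_WF=\sum_{b\subset W}\zeta_bF_b,
\end{equation}
where $F_b$ is a linear combination of the functions $\partial_b(F\circ\pi)$ with coefficients of total mass at most $|W|^2$. If $F$ depends on at most $n$ sites of $W$, then comparing sampling with and without replacement gives
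\begin{equation}\label{ens}
|\Pi_WF-E^W_\rho F|\le Cn^2\|F\|_\infty/|W| .
\end{equation}
Here $\rho$ is the density of $\eta$ in $W$, and $E_\rho^W$ integrates the coordinates in $W$.

For a probability $\mu$ and a positive function $\psi$ on $\{0,1\}^{\T_N}$, let $f=\mu/\psi$ and
\[
H(\mu|\psi)=E_\mu\log f,\qquad \cD(\mu|\psi)=N^2\sum_{b,\eta}\psi(\eta)c_b(\eta)\big(\sqrt{f(\eta^b)}-\sqrt{f(\eta)}\big)^2 .
\]
We write $\cD^0(\mu)$ when $\psi$ is uniform. Suppose that $|\partial_b\log\psi|\le1$ and that $F_b$ does not depend on $\eta_x,\eta_y$. Put $\Xi_b=N\eta_x(1-\eta_y)(1-e^{\partial_b\log\psi})$. Then
\begin{equation}\label{ibp}
\Big|NE_\mu\sum_b\zeta_bF_b-E_\mu\sum_b\Xi_bF_b\Big|\le C\Big(\cD(\mu|\psi)\sum_bE_\mu F_b^2\Big)^{1/2}.
\end{equation}
Indeed, when $\zeta_b=1$ we have $\mu(\eta)-\mu(\eta^b)=\psi(\eta^b)(f(\eta)-f(\eta^b))+N^{-1}\mu(\eta)\Xi_b$, and the Cauchy--Schwarz inequality applies.

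We call a probability $\psi$ \emph{concentrated} if $\log E_\psi e^{F-E_\psi F}\le C\sum_z\|D_zF\|^2_\infty$ for all $F$. Product measures are concentrated. For such $\psi$, the entropy inequality gives
\begin{equation}\label{conc1}
|(E_\mu-E_\psi)F|\le C\Big(H(\mu|\psi)\sum_z\|D_zF\|_\infty^2\Big)^{1/2}.
\end{equation}
Suppose that $F$ takes values in $\mathbb R^n$, $E_\psi F=0$ and $\sum_z\|D_z(v\cdot F)\|_\infty^2\le|v|^2$ for all $v$. Integrating over a Gaussian $v$, we get
\begin{equation}\label{conc2}
E_\psi e^{c|F|^2}\le2^n,\qquad E_\mu|F|^2\le C(H(\mu|\psi)+n).
\end{equation}

\medskip

We need one result from quantitative homogenization. Let $\Lambda$ be the centered cube of side $\ell$, where $\ell$ is a power of $3$. Let $\Lambda^-$ be its interior, and $\Lambda^*$ the set of bonds $(x,y)$ with $x\in\Lambda$. Define symmetric matrices by
\[
\xi\cdot\DD_\ell\,\xi=\min_f\frac1{|\Lambda|}\sum_{b\in\Lambda^*}E_\rho\big[c_b(\xi_b+\partial_bf)^2\big],\qquad
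\xi\cdot\DD_{*,\ell}^{-1}\,\xi=\max_v\frac1{|\Lambda|}\sum_{b\in\Lambda^*}E_\rho\big[2\xi_b\partial_bv-c_b(\partial_bv)^2\big].
\]
Here $f$ depends only on $\Lambda^-$, and $v$ is any local function. Both matrices are uniformly bounded and positive.

\begin{theorem}[Funaki, Gu and Wang {\cite[Sections 4--6]{FGW}}]\label{fgw}
There is $\gamma_1\in(0,1]$ such that $\chi(\rho)\big(|\DD_\ell(\rho)-\DD(\rho)|+|\DD_{*,\ell}(\rho)-\DD(\rho)|\big)\le C\ell^{-\gamma_1}$ for all $\rho\in(0,1)$.
\end{theorem}

\begin{lemma}\label{cell}
Let $f=f_{\rho,\xi}$ be a minimizer above. There are functions $J_b=J_{b,\rho,\xi}$, linear in $\xi$, independent of $\eta_x,\eta_y$ and supported in a cube $\Lambda'$ of side $\ell+C$, such that
\begin{equation}\label{cellid}
\sum_{b\in\Lambda^*}\zeta_b\big[c_b(\xi_b+\partial_bf)-(\DD(\rho)\xi)_b-J_b\big]=0,\qquad
\frac1{|\Lambda|}\sum_{b\in\Lambda^*}E_\rho J_b^2\le\frac{C\ell^{-\gamma_1}|\xi|^2}{\chi(\rho)} .
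\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be a maximizer for the vector $\DD\xi$, and put $J_b=c_b(\xi_b+\partial_bf-\partial_bv)$. The identity is the Euler--Lagrange equation of $v$. We test that equation against $f+\sum_z(\xi\cdot z)\eta_z$, and note that $\sum_b(\DD\xi)_bE_\rho\partial_bf=0$ by telescoping. This gives
\[
\frac1{|\Lambda|}\sum_bE_\rho[J_b^2/c_b]=\xi\cdot\DD_\ell\xi+\DD\xi\cdot\DD_{*,\ell}^{-1}\DD\xi-2\xi\cdot\DD\xi ,
\]
and Theorem \ref{fgw} applies.
\end{proof}

Let $R=N^{\epsilon_0}$. We take $\epsilon_0$ so small that the finitely many factors written $R^C$ below, whose exponents depend only on $d$, are at most $N^{1/4}$. Let $m_x$ be the density in the cube of side $R$ centered at $x$, and let $\Phi'=\DD$. The next lemma is a version of \eqref{cellid} that does not refer to a fixed density. Its proof is in the appendix.

\begin{lemma}\label{fd}
There are $\gamma_0\in(0,\epsilon_0/4)$ and functions $\phi^G$, $J_b$, linear in $G$, such that the following holds for $\|G\|_{C^3}\le1$.
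\begin{enumerate}
\item[(a)] The function $\hat\phi^G:=\phi^G-\la\eta,G\ra$ has the form $N^{-1}\sum_xf_x$. The functions $f_x$, $J_b$ and $N\partial_b\phi^G$ are bounded by $R$ and depend only on sites within distance $CR$ of $x$. Moreover $J_b$ does not depend on $\eta_x,\eta_y$.
\item[(b)] $N^2\cL\phi^G=\sum_xg_x:\Phi(m_x)+N\sum_b\zeta_bJ_b$, with deterministic $g_x=\nabla^2G(x/N)+O(1/N)$.
\item[(c)] For $\rho\in[0,1]$ and every $F$ depending on $n\ge1$ sites,
\[
E_\rho J_b^2\le CN^{-2\gamma_0},\qquad \Big|\frac d{d\rho}E_\rho\big[\eta_x(1-\eta_y)J_bF\big]\Big|\le CN^{-\gamma_0}\,n\,\|F\|_\infty .
\]
\item[(d)] Let $\Gamma_x=\sum_bc_b\zeta_b^2(N\partial_b\phi^G)^2$, summed over the $d$ bonds starting at $x$. Then, uniformly in $\rho$, $E_\rho\Gamma_x=2\chi(\rho)\nabla G(x/N)\cdot\DD(\rho)\nabla G(x/N)+O(N^{-\gamma_0})$.
\end{enumerate}
\end{lemma}

The martingale of Theorem \ref{bg} is
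\[
M_t(G)=N^{-d/2}\Big\{\big[\phi^{G_s}(\eta(s))\big]_{s=0}^t-\int_0^t(\partial_s+N^2\cL)\phi^{G_s}(\eta(s))\,ds\Big\}.
\]
Its jumps are at most $RN^{-1-d/2}\|G\|$, and $\la M(G)\ra_t=N^{-d}\int_0^t\sum_x\Gamma_x\,ds$. The quantity to be estimated is $\cY_t(G)=\ell_t(X,G)-M_t(G)$. We have $\cY_t=N^{-d/2}(Z_{0,t}-\EE Z_{0,t})$, where
\begin{equation}\label{defZ}
Z_{s,t}=-\big[\hat\phi^{G_u}(\eta(u))\big]_{u=s}^t+\int_s^t\big(\hat\phi^{\partial_uG_u}+V_u\big)(\eta(u))\,du,\qquad V_u=N^2\cL\phi^{G_u}-\la\eta,\mathcal A_uG_u\ra .
\end{equation}
We obtain tail bounds by estimating expectations conditioned on an arbitrary event. The following form of Yau's inequality is suited to this.

\begin{lemma}\label{yau}
Let $\psi_t>0$ be Lipschitz in $t$, and put $\cR_t=(N^2\cL\psi_t-\partial_t\psi_t)/\psi_t$. For every event $B$ and $s<t$,
\[
H(Q_t|\psi_t)+\int_s^t\cD(Q_u|\psi_u)\,du\le H(Q_s|\psi_s)+2h_B+\int_s^tE_{Q_u}\cR_u\,du .
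\]
\end{lemma}

\begin{proof}
Since $Q\le\PP/\PP[B]$, the function $Q_u(\eta)$ is Lipschitz in $u$. Let $g_u=\frac12\log((Q_u+\varepsilon)/\psi_u)$. The exponential of
\[
g_t(\eta(t))-g_s(\eta(s))-\int_s^t(\partial_ug_u+N^2e^{-g_u}\cL e^{g_u})(\eta(u))\,du
\]
has $\PP$-mean one. By Jensen's inequality, the $Q$-mean of this expression is at most $h_B$. Let $\varepsilon\to0$, and put $f=Q_u/\psi_u$. Since $\cL$ is symmetric for the counting measure,
\[
2N^2\sum_\eta\psi_u\sqrt f\,\cL\sqrt f=N^2E_{Q_u}[\cL\psi_u/\psi_u]-\cD(Q_u|\psi_u),
\]
and the claim follows.
\end{proof}

Let $W_x$ be the cube of side $R^{10}$ centered at $x$, and $\bar m_x$ the density in it. Suppose that $F_x$ is bounded by $CR^2$ and depends on sites within distance $CR$ of $x$. Then \eqref{tele}, \eqref{ens} and \eqref{ibp} give the one-block estimate
\begin{equation}\label{block}
\Big|E_\mu\sum_x\big(F_x-E_{\bar m_x}F_x\big)\Big|\le CN^d/R+R^CN^{d/2-1}\sqrt{\cD^0(\mu)} .
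\end{equation}

\begin{lemma}\label{apriori}
For every event $B$, $\sup_{t\le T}H(Q_t|\nu_t)\le C(h_B+N^{d-\gamma_0})$. If $h_B\le N^d$ and $\|G\|\le1$, then also
\begin{gather*}
|E_Q\la M(G)\ra_t-\Sigma_t(G)|\le C(N^{-\gamma_0}+N^{-d}h_B)^{1/2},\qquad |E_QM_t(G)|\le C\sqrt{h_B},\\
|E_Q\cY_t(G)|\le CN^{-d/2}(h_B+N^{d-\gamma_0}).
\end{gather*}
\end{lemma}

\begin{proof}
The entropy is always at most $CN^d$, so we assume $h_B\le N^d$. Lemma \ref{yau} with uniform $\psi$ gives $\int_0^T\cD^0(Q_t)dt\le CN^d$. Thus, inside time integrals, the replacement \eqref{block} costs $O(N^d/R)$. In particular $\int_0^T\sum_bE_{Q_t}J_b^2\,dt\le CN^{d-2\gamma_0}$. By \eqref{ibp}, the term $N\sum_b\zeta_bJ_b$ then contributes $O(N^{d-\gamma_0})$ to time integrals.

Let $\lambda_t=\log(\rho_t/(1-\rho_t))$ and $\psi_t=\nu_t\exp\hat\phi^{\lambda_t}$. The entropies relative to $\psi_t$ and $\nu_t$ differ by $O(RN^{d-1})$. By Taylor's formula,
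\[
\cR_t=N^2\cL\phi^{\lambda_t}+\frac12\sum_x\Gamma_x-\sum_x\partial_t\lambda_t(x/N)\big(\eta_x-\rho_t(x/N)\big)+O(R^3N^{d-1}).
\]
Up to $O(N^{d-\gamma_0})$ we may therefore replace $\cR_t$ by $\sum_x\Upsilon(x/N,\bar m_x)$, where
\[
\Upsilon(\cdot,m)=\nabla^2\lambda_t:\Phi(m)+\chi(m)\nabla\lambda_t\cdot\DD(m)\nabla\lambda_t-\partial_t\lambda_t\,(m-\rho_t).
\]
An integration by parts gives $\int\Upsilon(u,\rho_t(u))du=0$, and \eqref{hydro} gives $\partial_m\Upsilon(u,\rho_t(u))=0$. Applying \eqref{conc2} to $C|W_0|$ families of disjoint cubes, we find
\begin{equation}\label{quad}
E_{Q_t}\sum_x(\bar m_x-\rho_t(x/N))^2\le C\big(H(Q_t|\nu_t)+N^d/R\big).
\end{equation}
The entropy bound now follows from Lemma \ref{yau} and Gronwall's inequality.

The bound on the bracket follows from \eqref{block}, \eqref{quad} and Lemma \ref{fd}(d). The variable $\exp\{\pm\sqrt{h_B}M_t-h_B\la M\ra_t\}$ has $\PP$-mean at most one, so Jensen's inequality gives the bound on $E_QM_t$. Finally, $V_t$ may be replaced by $\sum_x\nabla^2G_t:(\Phi(\bar m_x)-\DD(\rho_t)\bar m_x)$, which is deterministic up to $C\sum_x(\bar m_x-\rho_t(x/N))^2$. We use this in \eqref{defZ}, under both $Q$ and $\PP$, to get the last bound.
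\end{proof}

\section{Semigroup Estimates}\label{s3}

In this section time is microscopic. Fix small $\delta>0$ and $0<\epsilon_1<\delta/2$, and put
\[
r_0=N^{\epsilon_1},\qquad\sigma=r_0/N,\qquad t_*=N^{2-2\delta},\qquad\vartheta=\sigma\sqrt{t_*}=r_0N^{-\delta}.
\]
Cut $\T_N$ by a grid into boxes with sides between $r_0$ and $2r_0$, called \emph{cells}. Let $\nu$ be a product measure whose densities $\rho_x$ are constant on cells, lie in a fixed compact subset of $(0,1)$, and differ by $O(\sigma)$ at neighbouring sites. Norms $\|\cdot\|_p$ refer to $\nu$, and $E^W$ integrates the coordinates in $W$ with respect to $\nu$. The Markov generator
\[
\cS=\sum_bc_b\,\zeta_b^\nu\,\partial_b,\qquad\zeta^\nu_b=\zeta_b\sqrt{\nu(\eta^b)/\nu(\eta)}=\zeta_b+O(\sigma),
\]
is reversible for $\nu$. Let $P_t=e^{t\cS}$.

For a nonempty set or tuple $A$ of sites, let $\st_r(A)$ be the maximum, over trees on $A$, of the product of $\la(z-z')/r\ra^{-d}$ over the edges $zz'$ of the tree. Put $\st=\st_1$. With constants depending on $|A|$,
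\begin{equation}\label{tree}
\st_r(A\cup z)\asymp\st_r(A)\,\la{\rm dist}(z,A)/r\ra^{-d},\qquad \st(A)\st(A')\le\st(A\cup A')\ \text{ if }A\cap A'\ne\emptyset .
\end{equation}
For the upper bound in the first relation, reattach the tree neighbours of $z$ to the closest of them. It follows that $\sum_z\st(A\cup z)\le C\log N\,\st(A)$. Moreover, if $0\le p(v)\le C\la v\ra^{-d}$ and $\sum_vp(v)\le C$, then
\begin{equation}\label{A1}
\sum_vp(v)\,\st_r(A\cup\{z+v\})\le C\log N\ \st_r(A\cup z).
\end{equation}
By \eqref{tree} it is enough to check this for $A=\{0\}$, and there one separates the region $|z+v|\le|z|/2$.

Write $f\prec g$ if $f\le C_\epsilon N^\epsilon g$ for every $\epsilon>0$. For functions bounded by a power of $N$, we write
\begin{align*}
F\in a\cE\quad&\text{if}\quad\|D_AF\|_p\prec a\,\st(A)\ \text{ for all }A\ne\emptyset,\\
(F_b)\in a\cT\quad&\text{if}\quad\|D_AF_b\|_p\prec a\,\st(A\cup b)\ \text{ for all }A\text{ and }b .
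\end{align*}
These bounds are required for all $p<\infty$, with constants depending on $|A|$, $p$ and $\epsilon$. By \eqref{tree} and the Leibniz rule, $\cT$ is closed under products, and $(F_b)\in\cT$ implies $\sum_bF_b\in\cE$. The aim of this section is the following lemma.

\begin{lemma}\label{semi}
Let $F\in\cE$. Uniformly in $0\le t\le t_*$,
\[
P_tF\in\la t\ra^{-\varkappa}\cE,\qquad(\partial_bP_tF)\in\la t\ra^{-\varkappa-1/2}\,\cT
\]
with $\varkappa=0$. If $F=\cS g$ and $(\partial_bg)\in\cT$, the same holds with $\varkappa=1/2$. In particular, $\cS P_tF=P_{t/2}\cS P_{t/2}F\in\la t\ra^{-1}\cE$ for every $F\in\cE$.
\end{lemma}

We first prove a resolvent estimate in $L^2$.

\begin{lemma}\label{res}
Let $F$ and $\varkappa$ be as above, $m\ge3$, and $r=N^\epsilon$ with $\epsilon$ small enough. Suppose that $|\arg\sz|\le3\pi/4$ and $1/t_*\le|\sz|\le r^{-2}$. Then $u=(\sz-\cS)^{-1}F$ satisfies, for $|A|\le m-2$,
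\[
\|D_Au\|_2\le Cr^C|\sz|^{\varkappa-1}\st(A)\quad(A\ne\emptyset),\qquad\|D_A\partial_bu\|_2\le Cr^C|\sz|^{\varkappa-1/2}\st(A\cup b).
\]
The exponent of $r$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
We use the scales $\ell_2=\sqrt r$, a power of three $\ell_1\asymp\ell_2^{1/C_1}$, and $K=\ell_1^{1/C_1}$, where $C_1=C_1(m)$ is large. Put $\iota=\ell_1^{-\gamma_1/2}$. We show that a smoothed version of $u$ solves the resolvent equation for independent particles with relative error $K^C\iota$. In a weighted norm, inverting that equation loses only a power of $K$, so the error can be absorbed.

\smallskip\noindent\emph{Step 1: coordinates.} Let $\chi_z=\chi(\rho_z)$, and let $\hat u(A)$ be the coefficients of $u$ in the orthonormal basis $\prod_{z\in A}(\eta_z-\rho_z)/\sqrt{\chi_z}$. We call a set $A$ a \emph{vertex}, and a pair $(b,A)$ with $A\cap b=\emptyset$ an \emph{edge}. Their supports are $A$ and $A\cup b$, and their degrees are $|A|$ and $|A|+1$. Norms without an index are $\ell^2$ norms. Put $\sd\hat u(b,A)=\hat u(A\cup y)-\hat u(A\cup x)$. A direct computation gives
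\[
(\chi_x\chi_y)^{1/4}\,\widehat{\partial_bu}(A)=(\sd+\mathsf e)\hat u(b,A),\qquad|\mathsf e\hat u(b,A)|\le C\sigma\max_{\emptyset\ne A'\subset b}|\hat u(A\cup A')|,
\]
and $-\cS=(\sd+\mathsf e)^*\hat c\,(\sd+\mathsf e)$. Here $\hat c$ acts, for each $b$, as the matrix of multiplication by $c_b$. It is bounded and uniformly positive, and it changes $A$ only within a bounded distance of $b$.

We may assume $\hat F(\emptyset)=0$. For every $k$ we have $\sum_{|A|=k}\|D_AF\|_2^2\prec N^d$, so the part of $\hat F$ of degree above $K/4$ is negligible. Let $\mathsf w=\exp\{-c\,(K/2-{\rm degree})_+\}$ with $c$ small, and pair the equation with $\mathsf w^2\hat u$. The operator $\sd$ commutes with $\mathsf w$, and $\mathsf w\hat c\mathsf w^{-1}$ is close to $\hat c$. The commutator with $\mathsf e$ has relative size $O(\sigma\sqrt K)=o(|\sz|^{1/2})$. Hence $\|\mathsf w\hat u\|\le C|\sz|^{-1}\|\mathsf w\hat F\|$, which is negligible. We discard the part of $\hat u$ of degree above $K/2$. From now on the equation involves only degrees at most $K$.

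For $\bo\in\T_N^m$, let $\cC_j(\bo)$ be the collection of supports that come within distance $jr$ of each of $o_1,\dots,o_m$. Define
\[
\|f\|_{(m)}=\max_{\bo}\ \st_r(\bo)^{-1}\|\one_{\cC_1(\bo)}f\| .
\]
By covering, $\|\one_{\cC_j(\bo)}f\|\le C\st_r(\bo)\|f\|_{(m)}$ for fixed $j$. Call $\bo$ \emph{separated} if its points are more than $10r$ apart. If $\bo$ is not separated, deleting one point gives
\begin{equation}\label{nonsep}
\|\one_{\cC_1(\bo)}f\|\le C\st_r(\bo)\|f\|_{(m-1)} .
\end{equation}
If $\bo$ is separated, then $\|\one_{\cC_1(\bo)}\hat F\|^2\le\sum\|D_{\{z_1,\dots,z_m\}}F\|_2^2$, summed over $|z_i-o_i|\le r$. So $\|\hat F\|_{(m)}\le Cr^C$ for $F\in\cE$. The same bound holds for the edge function formed by a family in $\cT$.

Put $\sg=(|\sz|^{1/2}\hat u,\sd\hat u)$, $\mathsf M=\|\sg\|_{(m)}$ and $j=\hat c\,\sd\hat u$. Moving the terms that contain $\mathsf e$ to the right, we get
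\begin{equation}\label{eqn}
\sz\hat u+\sd^*j=|\sz|^{1/2}s_0+\sd^*s_1,\qquad\|s\|_{(m)}\le Cr^C|\sz|^{\varkappa-1/2}+K^C\vartheta\,\mathsf M .
\end{equation}
Since $\st_r\le r^{dm}\st$, it suffices to prove that $\mathsf M\le Cr^C|\sz|^{\varkappa-1/2}$.

We write $f\lhd a\,g$ if $\|\one_{\mathcal U}f\|\le K^Ca\|\one_{\mathcal U^+}g\|$ for every collection $\mathcal U$ of supports, where $\mathcal U^+$ is its neighbourhood of radius $C\ell_2$ for the Hausdorff distance. This implies $\|f\|_{(m)}\le K^Ca\|g\|_{(m)}$.

\smallskip\noindent\emph{Step 2: smoothing.} For $1\le k\le K$, regard a vertex function as a symmetric function of $\by\in\T_N^k$, equal to zero unless the $y_i$ are distinct. Regard an edge function $j$ as the vector field
\[
j^{i,a}(\by)=j\big((y_i,y_i+e_a),\{y_l\}_{l\ne i}\big),
\]
equal to zero unless this is an edge of degree $k$. With the weight $1/k!$ on $\T_N^k$, these maps are isometries. They turn $\sd^*$ into $\nabla^*$, the adjoint of the forward gradient on $\T_N^k$. The support of a tuple is the set of its entries.

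Let $q$ be the probability proportional to $\prod_a(1-|v_a|/\ell_2)_+$, and let $\tilde q=\ell_2^{-d}\one\{|v|\le2\ell_2\}$. Then $q\le C\tilde q$, and $|q(\cdot+v)-q|\le C|v|\ell_2^{-1}\tilde q$ for $|v|\le\ell_2$. Let $\sQ$ be the convolution with $q^{\otimes k}$. Let $\mathsf q$ denote $q^{\otimes k}$ with at most one factor replaced by $\tilde q$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{schur}
\mathsf q*(\one_Z|g|)\lhd\|\mathsf q*\one_Z\|_\infty^{1/2}\ g\qquad\text{for every set }Z .
\end{equation}
Define
\[
\mathsf p=\sQ\one_{\rm distinct}=1-O(K^2\ell_2^{-d}),\qquad\bar u=\sQ\hat u/\mathsf p,\qquad{\rm osc}(\bx)^2=\sum_{\by\ \rm distinct}\mathsf q(\bx-\by)|\hat u(\by)-\bar u(\bx)|^2 .
\]
We claim that
\begin{equation}\label{poin}
{\rm osc}\lhd\ell_2\,\sd\hat u,\qquad(\hat u-\bar u)\one_{\rm distinct}\lhd\ell_2\,\sd\hat u,\qquad\nabla\bar u-\sQ\sd\hat u\lhd\ell_2^{-1/2}\,\sd\hat u .
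\end{equation}

The squares of the first two quantities are bounded by averages of $|\hat u(\by)-\hat u(\by')|^2$, where $\by,\by'$ have distinct entries and are displacements of $\bx$ with laws independent of $\bx$. Draw a third tuple $\by''$ from $q^{\otimes k}(\bx-\cdot)$. With probability at least $1/2$ its entries are distinct and avoid $\by$ and $\by'$. On this event, go from $\by$ to $\by''$ and then to $\by'$, changing one coordinate at a time. Each change moves one particle by at most $C\ell_2$, and is a product of at most $C\ell_2$ exchanges along bonds. Summing over $\bx$ and using the Cauchy--Schwarz inequality gives the first two bounds.

For the third bound, fix $\bx$ and put $\bar c=\bar u(\bx)$. For a unit step $e$ of the first particle,
\[
\mathsf p(\bx+e)\,\nabla_e\bar u(\bx)=\sQ\nabla_e\big[(\hat u-\bar c)\one_{\rm distinct}\big](\bx).
\]
Fix the set $A'$ of the other particles. The gradient on the right equals $\sd\hat u$, except at the two ends of each maximal run $z+e,\dots,z'-e$ of points of $A'$. Apart from the weight of $A'$, such a run contributes
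\[
q(x_1-z)\big[\hat u(A'\cup z')-\hat u(A'\cup z)\big]+\big[q(x_1-z'+e)-q(x_1-z)\big]\big[\hat u(A'\cup z')-\bar c\big].
\]
The first bracket is a sum of at most $K$ values of $\pm\sd\hat u$. The second is at most $CK\ell_2^{-1}\tilde q(x_1-z')$. In both terms the first particle is adjacent to another one, an event of $\mathsf q$-mass $O(K\ell_2^{-d})$. Now \eqref{schur} and the bound on osc prove \eqref{poin}.

\smallskip\noindent\emph{Step 3: the averaged flux.} Let $\bar\DD$ act on the $i$-th component of a vector field by $\DD(\rho_{x_i})$. We claim that
\begin{equation}\label{flux}
\|\sQ j-\bar\DD\,\sQ\sd\hat u\|_{(m)}\le K^C\iota\,\mathsf M+r^C\|s\|_{(m)} .
\end{equation}
By symmetry we consider the first component. Fix $\bx\in\T_N^k$ and a unit vector $\xi$. Take $f$ and $J_b$ from Lemma \ref{cell} with $\ell=\ell_1$, $\rho=\rho_{x_1}$ and $E_\rho f=0$. Let $\hat c^\rho$, $\hat J$ and $\hat f$ be the coefficients of $c_b$, $J_b$ and $f/\sqrt{\chi(\rho)}$ at the constant density $\rho$. Note that $\|\hat f\|\le\ell_1^C$. Integrating \eqref{cellid} against the function on $\Lambda'$ with coefficients $v$, we get
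\begin{equation}\label{weak}
\sum_{b\in\Lambda^*}\big[\xi_b\,\hat c^\rho\sd v-(\DD(\rho)\xi)_b\,\sd v\big](b,\emptyset)=\la\hat J,\sd v\ra-\la\sd\hat f,\hat c^\rho\sd v\ra .
\end{equation}
For a site $w$ and $\by'=(y_2,\dots,y_k)$, put $\Theta_w(\by')=\prod_{l\ge2}q(x_l-y_l)\one\{|y_l-w|>3\ell_1\}$. Apply \eqref{weak} to $v(A)=\hat u(\by'\cup(w+A))$, $A\subset\Lambda'$. Multiply by $|\Lambda|^{-1}q(x_1-w)\Theta_w(\by')$, and sum over $w$ and over $\by'$ with distinct entries. Replacing $\hat c^\rho\sd v$ by $j$ produces an error $\lhd\ell_1^C\ell_2\sigma\,\sg$. It remains to examine the three terms of \eqref{weak}.

The left side becomes $\xi\cdot(\sQ j-\bar\DD\sQ\sd\hat u)^1(\bx)$ once we shift $q$ by at most $\ell_1$ and remove the indicators. By \eqref{schur}, the error is $\lhd(\ell_1/\ell_2)^{1/2}\sg$.

Next, $|\Lambda|^{-1}|\la\hat J,\sd v\ra|\le C\iota\,g(w,\by')$, where $g^2=|\Lambda|^{-1}\sum_{b\in\Lambda^*}\sum_A|\sd v(b,A)|^2$. A given edge occurs for at most $|\Lambda|$ values of $w$, and $w$ then determines the sets $\by'$ and $A$. Hence $g\lhd\sd\hat u$, and this term is $\lhd\iota\,\sg$.

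For the last term, fix $w$ and test \eqref{eqn} against the vertex function
\[
\sum_{\by'}\Theta_w(\by')\sum_{\emptyset\ne A\subset\Lambda^-}\hat f(A)\,\one_{\by'\cup(w+A)} .
\]
Its gradient has two parts. The bonds in $w+\Lambda^*$ give $\Theta_w\,\sd\hat f$, and pairing this with $j$ gives exactly the term we want. The other bonds give $\hat f\,\nabla\Theta_w$. There the derivative either falls on a factor $q$ and gains $1/\ell_2$, or it falls on an indicator and confines one $y_l$ to a set of $\tilde q$-mass $O((\ell_1/\ell_2)^d)$. We remove $\hat f$ by the Cauchy--Schwarz inequality in $A$. Since $A\ne\emptyset$, a given vertex or edge occurs for at most $K|\Lambda'|$ values of $w$. So by \eqref{schur}, the pairing of $\hat f\,\nabla\Theta_w$ with $j$ is $\lhd\ell_1^C\ell_2^{-1/2}\sg$. In the same way, the contribution of $\sz\hat u$ is $\lhd\ell_1^C|\sz|^{1/2}\sg$, and that of the right side of \eqref{eqn} is $\lhd\ell_1^Cs$. This proves \eqref{flux}.

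Now apply $\sQ$ to \eqref{eqn}, and use $\sQ\hat u=\mathsf p\bar u$, \eqref{poin} and \eqref{flux}. For small $\epsilon$ we have $r^C\vartheta\le\iota$, and therefore
\begin{equation}\label{hom}
(\sz+\nabla^*\bar\DD\nabla)\bar u=|\sz|^{1/2}\mathsf f_0+\nabla^*\mathsf f_1,\qquad\|\mathsf f\|_{(m)}\le K^C\iota\,\mathsf M+Cr^C|\sz|^{\varkappa-1/2}.
\end{equation}
Also $\bar\sg=(|\sz|^{1/2}\bar u,\nabla\bar u)$ satisfies $\|\bar\sg\|_{(m)}\le K^C\mathsf M$.

\smallskip\noindent\emph{Step 4: independent particles.} Fix a separated $\bo$. Regard functions of $k\ge m$ particles as functions of the first $m$ positions, with values in the Hilbert space of the remaining positions and of $k$. Let $|f|_{\bo}$ be the $\ell^2$ norm over the region $|x_i-o_i|\le3r$, $i\le m$. By symmetry $\|\one_{\cC_3(\bo)}\bar\sg\|\le K^C|\bar\sg|_{\bo}$, while $|f|_{\bo'}\le C\st_r(\bo')\|f\|_{(m)}$ for every $\bo'$.

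Let $\mathsf A$ be the operator $\nabla^*\bar\DD\nabla$ with the matrix of the $i$-th particle frozen at $o_i$, for $i\le m$. With $\omega=e^{-i\arg\sz/2}$,
\[
(\sz+\mathsf A)^{-1}=\omega\int_0^\infty e^{-t\omega(\sz+\mathsf A)}dt .
\]
The exponential factorizes. On each of the first $m$ particles it is a constant coefficient heat kernel. By the Fourier transform, its differences of order $n\le2$ are bounded by $C\la t\ra^{-n/2}p_t(v)$, where $p_t(v)=\la t\ra^{-d/2}\la v/\la t\ra^{1/2}\ra^{-d-2}$, periodized. On the other particles it is an $\ell^2$ contraction, and by the spectral theorem a gradient on either side gains $K^C\la t\ra^{-1/2}$. A factor $|\sz|^{1/2}$ gains $C\la t\ra^{-1/2}$, at the expense of part of $e^{-c|\sz|t}$. By Minkowski's inequality, the contribution of $\mathsf f$ to $|\bar\sg|_{\bo}$ is at most
\[
K^C\int_0^\infty\frac{e^{-c|\sz|t}}{\la t\ra}\sum_{\mathbf v}\prod_{i\le m}p_t(v_i)\,|\mathsf f|_{\bo+\mathbf v}\,dt\ \le\ K^C(\log N)^{m+1}\,\st_r(\bo)\,\|\mathsf f\|_{(m)} .
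\]
Here we used \eqref{A1} once for each variable. Freezing the matrices adds a source whose norm at $\bo+\mathbf v$ is at most $C\sigma(r+|\mathbf v|)|\bar\sg|_{\bo+\mathbf v}$. The same computation bounds its contribution by $K^C\vartheta\,\st_r(\bo)\mathsf M$. Hence
\begin{equation}\label{free}
\|\one_{\cC_3(\bo)}\bar\sg\|\le\st_r(\bo)\big(K^C\iota\,\mathsf M+Cr^C|\sz|^{\varkappa-1/2}\big).
\end{equation}

\smallskip\noindent\emph{Step 5: removing the smoothing.} For a support $A$, let
\[
\varphi(A)=\prod_{i\le m}\min\{1,(2-{\rm dist}(o_i,A)/r)_+\}.
\]
It changes by $O(1/r)$ between any two supports connected by $\sd$ or by $\hat c$. Test \eqref{eqn} against the vertex function $\varphi^2(\hat u-\bar u)$. By \eqref{poin}, its gradient is $\varphi^2(\sd\hat u-\sd\bar u)$ up to an error $\lhd(\ell_2/r)\sg$, and $|\sz|^{1/2}(\hat u-\bar u)\lhd(\ell_2/r)\sg$. The positivity of $\hat c$ gives
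\[
\|\one_{\cC_1(\bo)}\sg\|^2\le K^C\st_r(\bo)\,\mathsf M\,\|\one_{\cC_3(\bo)}\bar\sg\|+\st_r(\bo)^2\Big(K^C\frac{\ell_2}r\,\mathsf M^2+r^C\mathsf M\,\|s\|_{(m)}\Big).
\]
We combine this with \eqref{free} for separated $\bo$, and use \eqref{nonsep} for the others. The result is
\[
\mathsf M^2\le C\|\sg\|_{(m-1)}^2+K^C\iota\,\mathsf M^2+Cr^C|\sz|^{\varkappa-1/2}\,\mathsf M .
\]
For large $C_1$ we have $K^C\iota\le1/2$. The same inequality holds for every smaller number of points, and for one point the first term is absent. Induction completes the proof.
\end{proof}

To pass from $L^2$ to $L^p$, we use that functions symmetrized over blocks are nearly polynomials of bounded degree. Let $F^{\le k}$, $F^{=k}$ and $F^{>k}$ be the parts of $F$ of the indicated degrees. Recall the hypercontractive inequality $\|F^{\le k}\|_p\le C_{k,p}\|F\|_2$.

\begin{lemma}\label{low}
Let $\Pi$ be the product of the operators $\Pi_W$ over a partition that refines the cells and whose blocks have at least $N^\epsilon$ sites. Suppose that $F$ is bounded by a power of $N$ and $\|D_AF\|_2\prec\st(A)$ for all $A\ne\emptyset$. Then for all $J$ and $p$, $\|(\Pi F)^{>k}\|_p\le CN^{-J}$ for every sufficiently large $k$.
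\end{lemma}

\begin{proof}
Block permutations $\pi$ preserve $\nu$, so $\|D_A\Pi F\|_2\prec\avg_\pi\st(\pi A)$. Given the image of one point, $\pi A$ is uniform on at least $cN^{\epsilon(|A|-1)}$ sets. So this average is $\prec N^{-\epsilon(|A|-1)}$, while its sum over the sets $A$ of a given size is $\prec N^d$. Therefore
\[
\|(\Pi F)^{>k}\|_2^2\le\sum_{|A|=k+1}\|D_A\Pi F\|_2^2\prec N^{d-\epsilon k}.
\]
Now interpolate with $\|(\Pi F)^{>k}\|_{2p}\le C_{k,p}\|F\|_\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{semi}]
Put $u_t=P_tF$. Fix $A$, a bond $b$ in the case of the gradient bound, $p\ge2$, an integer $n$, and $s=N^\epsilon$ with $\epsilon$ small. Refine the cells by a grid of blocks with sides of order $s^{1/4}$, and let $\Pi$ be as in Lemma \ref{low}.

By the pigeonhole principle there is $L\in[s^2,Cs^2]$ such that any two points of $A$ (or of $A\cup b$) are at distance at most $L$ or at least $100(n+1)L$. This divides the points into clusters. For $0\le j\le n$, let $B_i^j$ be the union of the blocks within distance $2(j+1)L$ of a fixed point of the $i$-th cluster. Put $\mathsf R^j=\prod_i(1-E^{B_i^j})$. In the case of the gradient bound, replace $E^{B_i^j}$ by $\Pi_{B_i^j}$ for the cluster containing $b$. These operators are bounded on $L^p(\nu)$ and commute with $\Pi$. The quantity to be estimated is at most $C\|\mathsf R^0u_t\|_p$.

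Consider two copies of the process generated by $\cS$, under the basic coupling, that initially differ only in $B_i^j$. Outside an event of negligible probability, they differ only in $B_i^{j+1}$ up to time $s$. If they have the same number of particles, they then differ by a permutation of $B_i^{j+1}$. Hence, for $t\le s$,
\begin{equation}\label{cone}
\mathsf R^jP_t=\mathsf R^jP_t\mathsf R^{j+1}\quad\text{up to an operator that is negligible on }L^\infty .
\end{equation}
For $t\le s$ this gives $\|\mathsf R^0u_t\|_p\prec s^C\st(A)$, respectively $s^C\st(A\cup b)$. The exponent depends only on $|A|$.

For $t\ge r^3$, write $P_t=(2\pi i)^{-1}\int e^{\sz t}(\sz-\cS)^{-1}d\sz$ along the arc $|\sz|=1/t$, $|\arg\sz|\le3\pi/4$, and the rays $\arg\sz=\pm3\pi/4$. The part $|\sz|>r^{-2}$ is negligible in $L^2$, and Lemma \ref{res} applies to the rest. For $t\le r^3$ we use the short time bound. Since $r$ is an arbitrarily small power of $N$, the lemma holds for $p=2$.

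Exclusion in a box of side $l$ has spectral gap at least $cl^{-2}$, so $\|(1-\Pi)P_s\|_{2\to2}\le Cs^{-1/4}$. Interpolation with $L^\infty$ gives $\|(1-\Pi)P_s\|_{p\to p}\le Cs^{-1/(2p)}$. The operator $\mathsf R^j$ does not raise the degree. Thus Lemma \ref{low} and hypercontractivity give $\|\mathsf R^j\Pi u_t\|_p\le C\|\mathsf R^ju_t\|_2+CN^{-J}$ for any $J$. Together with \eqref{cone},
\[
\|\mathsf R^ju_t\|_p\le C\|\mathsf R^ju_t\|_2+Cs^{-1/(2p)}\|\mathsf R^{j+1}u_{t-s}\|_p+CN^{-J}.
\]
For $t\ge2ns$ we iterate this $n$ times, with $n$ so large that the remainder is $O(N^{-J})$. By telescoping, \eqref{tele} and the case $p=2$, each $L^2$ norm obeys the desired bound up to a factor $s^C$, whose exponent does not depend on $n$. For $t<2ns$ we use the short time bound with $s^2$ in place of $s$. Since $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\section{Reference Measures}\label{s4}

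We call a positive probability $\psi$ \emph{regular} if it has the following two properties.
\begin{enumerate}
\item[(R1)] For every site $z$, $\|D_z\log\psi\|_\infty\le C$ and $\sum_{z'}\|D_zD_{z'}\log\psi\|_\infty\le N^{-\delta/2}$.
\item[(R2)] $N\partial_b\log\psi=\sum_iF_{b,i}$, where $F_{b,i}$ depends on a set $S_{b,i}\supset b$ of at most $N^\delta$ sites, and $\sum_{b,i:\,z\in S_{b,i}}\|F_{b,i}\|_\infty\le N^\delta$ for every $z$.
\end{enumerate}

\begin{lemma}\label{ref}
Fix an integer $n_0$. Let $0\le t_0<t_1<\dots<t_{n_0}<t_0+N^{-2\delta}\le T$, and let $\|\lambda_j\|_{C^1}\le N^{-\delta}$ for $1\le j\le n_0$. There are regular measures $\psi_t$, $t_0\le t\le t_0+N^{-2\delta}$, with the following properties. They are Lipschitz in $t$ between the times $t_j$, and
\[
\psi_{t_0}=\nu_{t_0},\qquad\psi_{t_j}\propto e^{\la\eta,\lambda_j\ra}\psi_{t_j-}.
\]
The measure $\psi_t$ depends only on the $\lambda_j$ with $t_j\le t$. For a.e.\ $t$ and every probability $\mu$,
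\begin{equation}\label{resid}
E_\mu\cR_t\le\tfrac12\cD(\mu|\psi_t)+\beta_tH(\mu|\psi_t)+1,\qquad E_{\psi_t}|\cR_t|\le N^{-d},
\end{equation}
where $\cR_t$ is as in Lemma \ref{yau}, $\beta_t\ge0$ and $\int\beta_t\,dt\le1$.
\end{lemma}

\begin{proof}
We use microscopic time $t\in[0,t_*]$, counted from $t_0$, and let $s_j=N^2(t_j-t_0)$. Let $\nu$ be the measure of Section \ref{s3} obtained by freezing $\rho_{t_0}$ on each cell. Below, the exponents in the factors $r_0^C$ depend only on $d$. We choose $\epsilon_1$ so that all these factors are at most $N^{\delta/4}$.

\smallskip\noindent\emph{Step 1: an approximate solution in $L^p(\nu)$.} The function $e^\Psi$ solves the forward equation if and only if $\partial_t\Psi=\sum_bc_b(e^{\zeta_b\partial_b\Psi}-1)$. We truncate the exponential and consider
\[
\partial_t\Psi=\cS\Psi+\mathcal Q(\Psi),\qquad\mathcal Q(\Psi)=\sum_bc_b\Big[(\zeta_b-\zeta_b^\nu)\partial_b\Psi+\sum_{i=2}^{10d}\frac{(\zeta_b\partial_b\Psi)^i}{i!}\Big].
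\]
Let $g_t=\log\nu_{t_0}+\sum_{j\ge1:\,s_j\le t}\la\eta,\lambda_j\ra$. Starting from $u^{(0)}=0$, define
\[
u^{(n+1)}_t=\int_0^tP_{t-s}\big[\cS g_s+\mathcal Q(g_s+u^{(n)}_s)\big]ds .
\]
Put $\mathsf b_t=\sum_{j\ge0:\,s_j\le t}\la t-s_j\ra^{-1/2}$, so that $\mathsf b_t\ge\sigma$. By Lemma \ref{semi}, the term containing $\cS g$ lies in $\vartheta\cE$, its gradient lies in $\sigma\cT$, and its time derivative lies in $\sigma\mathsf b_t\cE$. For a source in $a\cE$, the corresponding classes are $at_*\cE$, $a\sqrt{t_*}\,\cT$ and $a\cE$.

If $(\partial_b\Psi)\in\sigma\cT$, then $\mathcal Q(\Psi)\in\sigma^2\cE$. Changing the gradient by an element of $a\cT$, $a\le\sigma$, changes $\mathcal Q(\Psi)$ by an element of $\sigma a\cE$. So each iteration gains a factor $\vartheta$. After $n_1$ iterations, $u=u^{(n_1)}$ and $\Psi=g+u$ satisfy
\begin{equation}\label{picard}
u\in\vartheta\cE,\quad(\partial_bu)\in\sigma\cT,\quad\partial_tu,\ \cL\Psi\in\sigma\mathsf b_t\cE,\quad\|\cS\Psi+\mathcal Q(\Psi)-\partial_tu\|_2\prec N^d\vartheta^{n_1}.
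\end{equation}
The function $u$ is continuous in $t$. Between the $s_j$, it and its first two time derivatives are bounded by a power of $N$.

\smallskip\noindent\emph{Step 2: bounds for all configurations.} For a set $S$ of cells, let
\[
F_S=\prod_{W\in S}(1-E^W)\prod_{W\notin S}E^W\,F,
\]
so that $F=\sum_SF_S$. The \emph{terms} of $F$ are the $F_S$, with support $S$. The terms of a family $(F_b)$ are the $(F_b)_S$, with support $S$ together with the cells meeting $b$. We say that a function or a family is $O_*(a)$ if its supports have bounded cardinality and, for each cell, the sup norms of the terms whose support contains that cell add up to at most $Cr_0^Ca$. Products of families, and sums over $b$, obey the obvious rules. Since $|\hat F(A)|\le\|D_AF\|_2$, any part of bounded degree of an element of $a\cE$ or $a\cT$ is $O_*(a)$.

Let $\Pi$ now symmetrize over each cell, and let $k$ be a large integer. For $1\le|S|\le k$ put $w_S=(1-\Pi)u_S$. By \eqref{tele} and \eqref{picard},
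\[
\|w_S\|_p+\|\partial_tw_S\|_p\prec M_S/r_0,\qquad M_S:=r_0^C\sigma\sum_A\st(A),
\]
where $A$ contains one site from each cell of $S$. For each $\eta$, let $\tilde w_S$ be $w_S$ stopped at the first time when $|w_S|$ or $|\partial_tw_S|$ exceeds $M_S$. Markov's inequality on a fine time grid shows that stopping before $t_*$ has negligible $\nu$-probability. Define
\[
\tilde u=\Pi u^{\le k}+(1-\Pi)\sum_{1\le|S|\le k}\tilde w_S,\qquad\tilde\Psi=g+\tilde u,\qquad\psi\propto e^{\tilde\Psi}.
\]

The coefficients of $\partial_b(u^{\le k})$ agree with those of $(\partial_bu)^{\le k-1}$ up to $O(\sigma)\hat u(A\cup b)$. So this family is $O_*(\sigma)$, and by \eqref{tele} so is $(1-\Pi)u^{\le k}$. It follows that
\begin{equation}\label{sup}
\tilde u=O_*(\vartheta),\qquad(\partial_b\tilde\Psi)=O_*(\sigma),\qquad\partial_t\tilde u=O_*(\sigma),\qquad\Pi\partial_t\tilde u=O_*(\sigma\mathsf b_t).
\end{equation}
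Thus $\psi$ is regular and $\log(\psi/\nu)=O_*(\vartheta)$. The construction uses only the past, and $\tilde u$ is Lipschitz in time with $\tilde u_0=0$. It remains to prove \eqref{resid}.

\smallskip\noindent\emph{Step 3: the residual is small under $\nu$.} Call a function or a family \emph{null} if the $L^2(\nu)$ norms of all its terms add up to at most $Cr_0^CN^{-10d}$. For $F\in\cE$ and fixed $n$,
\begin{equation}\label{tail}
\sum_{|S|=n}\|F_S\|_2\le C_nN^Cr_0^{-cn}.
\end{equation}
To see this, choose in $S$ a maximal family $S'$ of cells no two of which touch. Then $|S'|\ge3^{-d}n$, and each $S'$ comes from boundedly many $S$. Let $A$ contain one site from each cell of $S'$. All the $\st(A)$ are comparable, so
\[
\|F_S\|_2\le\Big\|\prod_{W\in S}(1-E^W)F\Big\|_2\le\Big(\sum_A\|D_AF\|_2^2\Big)^{1/2}\prec r_0^{-d|S'|/2}\sum_A\st(A).
\]
Summing over $S'$ gives \eqref{tail}. The second quantity in this chain shows that the same bound holds for $\|\sum_{|S|\ge n}F_S\|_2$.

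Put $\cR^0=\cS\tilde\Psi+\mathcal Q(\tilde\Psi)-\partial_t\tilde u$. It is $O_*(\sigma)$. It satisfies \eqref{tail} with exponents independent of $k$ and $n_1$. Indeed, in a product of at most $10d$ terms involving $n$ cells, one factor involves at least $cn-C$ cells, and the other factors are bounded by \eqref{sup}.

There are at most $N^{dn}$ sets of fewer than $n$ cells. Hence there is $J$, independent of $k$ and $n_1$, such that \eqref{tail} and $\|F\|_2\le N^{-J}$ imply that a function with bounded supports is null. We fix $n_1$ so that the residual in \eqref{picard} is $o(N^{-J})$. By Lemma \ref{low} and \eqref{tail}, the $L^2$ norms of $\tilde u-u$ and $\partial_t(\tilde u-u)$ are smaller than any prescribed power of $N$ when $k$ is large. By interpolation, the same is true of $\partial_b(\tilde u-u)$ in $L^4$. So $\cR^0$ is null for large $k$.

\smallskip\noindent\emph{Step 4: the structure of the residual.} The bound $O_*(\sigma)$ is too weak to be integrated up to time $t_*$. We claim that
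\begin{equation}\label{split}
\cR^0=\sum_b\zeta_bK_b+K',\qquad(K_b)=O_*(\sigma),\qquad K'=O_*(\sigma\mathsf b_t),
\end{equation}
where $(K_b)$ and $K'$ are null, and $K_b$ does not depend on $\eta_x,\eta_y$.

Applying \eqref{tele} to each term, cell by cell, puts $(1-\Pi)\cR^0$ in the form of the first sum. For $\Pi\cR^0$, let $F_b=c_b\partial_b\Psi$ and
\[
U_b=\Pi\big[\zeta_b(c_b\partial_b\tilde\Psi-F_b^{\le k})\big],\qquad K'=\Pi\cR^0-\sum_bU_b .
\]
Since $F_b$ does not depend on $\eta_x,\eta_y$,
\begin{equation}\label{deg}
\zeta_bF_b^{\le k}=(\zeta_bF_b)^{\le k+1}-(\rho_x-\rho_y)F_b^{=k+1}.
\end{equation}
The family $(U_b)$ is $O_*(\sigma)$ and satisfies \eqref{tail}. By \eqref{deg} and Lemma \ref{low}, $\|U_b\|_2$ is smaller than any prescribed power of $N$ for large $k$. So $(U_b)$ and $K'$ are null.

Let $W$ be the union of the cells meeting $b$. By antisymmetry in $x$ and $y$ we have $\Pi_WU_b=0$. Thus \eqref{tele} puts $\sum_bU_b$ in the form of the first sum in \eqref{split}. Finally,
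\[
K'=\Pi\Big[\sum_b\zeta_bF_b^{\le k}+(\cS-\cL)\tilde\Psi+\mathcal Q(\tilde\Psi)-\partial_t\tilde u\Big].
\]
By \eqref{deg} and \eqref{picard}, the sum equals $(\cL\Psi)^{\le k+1}+O_*(\sigma^2)=O_*(\sigma\mathsf b_t)$. The next two terms are $O_*(\sigma^2)$, and the last is covered by \eqref{sup}. This proves \eqref{split}.

\smallskip\noindent\emph{Step 5: conclusion.} Let $Y$ be a sum of nonnegative functions, each depending on boundedly many cells, such that the sup norms of those involving any given cell add up to at most $1$. For $0\le s\le1$, consider the probability proportional to $e^{sY}\psi$. Its conditional law on boundedly many cells, given the others, has bounded density with respect to $\nu$. Differentiating in $s$, we get $\log E_\psi e^Y\le CE_\nu Y$, and so $E_\mu Y\le H(\mu|\psi)+CE_\nu Y$. We apply this to the absolute values of the terms in \eqref{split}:
\[
\sum_bE_\mu|K_b|\le r_0^C\sigma H(\mu|\psi)+N^{-9d},\qquad E_\mu|K'|\le r_0^C\sigma\mathsf b_tH(\mu|\psi)+N^{-9d}.
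\]
By \eqref{ibp}, \eqref{sup} and Young's inequality,
\[
N^2E_\mu\sum_b\zeta_bK_b\le\tfrac12\cD(\mu|\psi)+N^2r_0^C\sigma\sum_bE_\mu|K_b| .
\]
The function $\cR$ equals $N^2\cR^0$, plus a Taylor remainder of size $O(N^{-6d})$, plus a constant coming from the normalization. That constant is also $O(N^{-6d})$, because $E_\psi\cR=0$. So \eqref{resid} holds with $\beta=N^2r_0^C\sigma\mathsf b$, whose integral in macroscopic time is at most $Cr_0^C\vartheta\le1$.
\end{proof}

\section{Super-exponential Decay}\label{s5}

In this section we prove Theorem \ref{bg}. We take $\delta$ small compared with $\gamma_0$. The exponents $C$ in $N^{C\delta}$ and $n^C$ depend only on $d$.

By (R1), the Dobrushin matrix of a regular measure has row and column sums $O(N^{-\delta/2})$. This remains true after conditioning on any set of sites or tilting by a linear function. By \cite{Kul}, all these measures are concentrated, with a uniform constant. By Dobrushin's comparison theorem \cite{Fol}, for every set $V$ the matrix
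\begin{equation}\label{dob}
\big\|D_zE_\psi[\eta_{z'}|\eta_V]\big\|_\infty\quad(z\in V,\ z'\notin V)\quad\text{has row and column sums }O(N^{-\delta/2}).
\end{equation}
Taking for $V$ a single site shows that the covariance matrix of $\eta$ is uniformly positive.

Let $n=N^{3\delta}$, and let $\mathsf P_n$ be the orthogonal projection of $\ell^2(\T_N)$ on the Fourier modes $|k|\le n$. The next lemma is a logarithmic Sobolev inequality modulo these modes. Its proof is in the appendix.

\begin{lemma}\label{lsi}
For regular $\psi$ and every probability $\mu$,
\[
H(\mu|\psi)\le C\Big(N^{-4\delta}\cD(\mu|\psi)+E_\mu\|\mathsf P_n(\eta-E_\psi\eta)\|^2+n^d\Big).
\]
\end{lemma}

Recall the function $V_t$ from \eqref{defZ}.

\begin{lemma}\label{response}
Let $\psi$ be regular, and suppose that $\sum_x(E_\psi\eta_x-\rho_t(x/N))^2\le CN^{d-\gamma_0}$. Let $\|G\|\le1$ and $\cH=1+H(\mu|\psi)+\cD(\mu|\psi)$. Then
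\[
|(E_\mu-E_\psi)V_t|\le CN^{(d-\gamma_0)/2}\sqrt{\cH}+C\cH .
\]
\end{lemma}

\begin{proof}
We treat the two terms of Lemma \ref{fd}(b) separately.

Let $m^\psi_x=E_\psi m_x$ and $Y_x=m_x-m_x^\psi$. Write $\Phi(m_x)=\Phi(m^\psi_x)+\DD(m^\psi_x)Y_x+\Phi_x(Y_x)$. The linear part differs from $\la\eta,\mathcal A_tG_t\ra$ by an affine function whose coefficients have $\ell^2$ norm $O(N^{(d-\gamma_0)/2})$, so \eqref{conc1} applies to it. Let $Y'_x$ be $Y_x$ truncated at $\pm N^{-\gamma_0}$. Each $D_z$ of $\sum_xg_x:\Phi_x(Y'_x)$ is $O(N^{-\gamma_0})$, so \eqref{conc1} applies again.

The rest is bounded by $C\sum_xY_x^2\one\{|Y_x|>N^{-\gamma_0}\}$. For a family of sites with disjoint cubes, we sum over the set of sites where the indicator is one and use \eqref{conc2}. This gives
\[
E_\psi\exp\Big\{cR^d\sum_xY_x^2\one\{|Y_x|>N^{-\gamma_0}\}\Big\}\le\big(1+2e^{-cR^dN^{-2\gamma_0}}\big)^{N^d}\le2 .
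\]
The torus splits into $CR^d$ such families. So the rest has mean at most $C\cH$ under both $\mu$ and $\psi$.

We turn to $N\sum_b\zeta_bJ_b$. By (R2), $\cD^0(\mu)\le C\cD(\mu|\psi)+CN^{d+2\delta}$. Then \eqref{block} gives $\sum_bE_\mu J_b^2\le C(N^{d-2\gamma_0}+\cH)$. By \eqref{ibp}, applied to $\mu$ and to $\psi$, it suffices to estimate $(E_\mu-E_\psi)\sum_b\Xi_bJ_b$. Note that $\|\Xi_b\|_\infty$ and $\sum_b\|D_z\Xi_b\|_\infty$ are $O(N^\delta)$. By \eqref{tele},
\[
\sum_b(1-\Pi_{W_x})(\Xi_bJ_b)=\sum_b\zeta_bF_b,
\]
where $\|F_b\|_\infty$ and $\sum_b\|D_zF_b\|_\infty$ are at most $R^CN^\delta$. By \eqref{ibp} and \eqref{conc1}, this sum contributes at most $R^CN^{d/2-1+2\delta}\sqrt\cH$.

By \eqref{conc1}, it remains to show that each $D_z$ of $\sum_b\Pi_{W_x}(\Xi_bJ_b)$ is $O(N^{-\gamma_0+C\delta})$. If $z\notin W_x$, the bond $b$ contributes at most
\[
\Pi_{W_x}|J_b|\cdot\|D_z\Xi_b\|_\infty\le CN^{-\gamma_0}\|D_z\Xi_b\|_\infty,
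\]
and these bounds can be summed over $b$.

If $z\in W$, then $D_z\Pi_WF$ is the average, over $z'\in W$, of the mean of $D_{z'}F$ over the configurations of $W\setminus z'$ that have as many particles as $\eta$ has in $W\setminus z$. Suppose that $F$ depends on $l$ sites. Since $\sum_{z'\in W}E^W_\rho D_{z'}F=\frac d{d\rho}E^W_\rho F$, the estimate \eqref{ens} gives
\[
|D_z\Pi_WF|\le\frac1{|W|}\Big(\sup_\rho\Big|\frac d{d\rho}E^W_\rho F\Big|+\frac{Cl^3\|F\|_\infty}{|W|}\Big).
\]
Expanding the exponential and using (R2), we write $\Xi_b=\eta_x(1-\eta_y)\sum_iF_i$, where $F_i$ depends on $l_i$ sites and $\sum_il_i^3\|F_i\|_\infty\le N^{C\delta}$. By Lemma \ref{fd}(c), each bond with $z\in W_x$ contributes $O(N^{-\gamma_0+C\delta}/|W_x|)$. There are $d|W_x|$ such bonds, and the proof is complete.
\end{proof}

Let $\psi_t$ be given by Lemma \ref{ref}. Consider an interval $[s,t]$ on which it is continuous, with left limits understood at a right endpoint $t_j$. By Lemma \ref{yau}, \eqref{resid} and Gronwall's inequality,
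\begin{equation}\label{gron}
\cH_Q:=1+\sup_{s\le u\le t}H(Q_u|\psi_u)+\int_s^t\cD(Q_u|\psi_u)\,du\le C\big(H(Q_s|\psi_s)+h_B\big).
\end{equation}
Let $Z^\psi_{s,t}$ be the number obtained from \eqref{defZ} by replacing each function of $\eta(u)$ with its $\psi_u$-mean. If the $\psi_u$ satisfy the hypothesis of Lemma \ref{response}, then that lemma, and \eqref{conc1} for the terms $\hat\phi$, give
\begin{equation}\label{intresp}
|E_QZ_{s,t}-Z^\psi_{s,t}|\le C\|G\|\big(N^{(d-\gamma_0)/2}\sqrt{\cH_Q}+\cH_Q\big).
\end{equation}
We now choose the tilts $\lambda_j$. The resulting bound involves the size of the slow modes,
\[
\cV=\int_0^T\sum_{|k|\le n}X_t(\theta_k)^2\,dt,
\]
which will be estimated afterwards.

\begin{lemma}\label{fit}
The interval $[0,T]$ can be covered by $O(N^{2\delta})$ intervals, each carrying regular measures $\psi_t$ that satisfy the hypothesis of Lemma \ref{response} and are such that, for every event $B$,
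\[
\cH_Q\le CN^{C\delta}\big(h_B+\EE\cV+E_Q\cV\big).
\]
\end{lemma}

\begin{proof}
On $[0,N^{-2\delta}]$ we use Lemma \ref{ref} without tilts. Since $H(Q_0|\nu_0)\le h_B$, the claims follow from \eqref{gron}, \eqref{conc1} and Lemma \ref{apriori}. It remains to treat the second half of an arbitrary window $[t_0,t_0+N^{-2\delta}]\subset[0,T]$.

Let $t_j=t_0+jN^{-3\delta}$ and $n_0=\lceil d/\delta\rceil+1$. Put $\mathfrak m_t=\|\mathsf P_n(\EE\eta(t)-E_{\psi_t}\eta)\|$. Average Lemma \ref{lsi} over an interval $[s,s']$ of length $N^{-3\delta}$ without tilts, and use \eqref{gron} twice. This gives
\begin{equation}\label{contr}
H(Q_{s'}|\psi_{s'})\le CN^{-\delta}H(Q_s|\psi_s)+C\Big(h_B+n^d+N^{3\delta}E_Q\cV+\sup_{[s,s']}\mathfrak m^2\Big).
\end{equation}

Let $H_j=H(\PP_{t_j}|\psi_{t_j-})$ and $n'=N^{\gamma_0/(2d+4)}$. We let $\lambda_j$ be the trigonometric polynomial of degree at most $n'$ that minimizes $H(\PP_{t_j}|\psi_{t_j})$. Tilting then does not increase the entropy of $\PP_t$. By Lemma \ref{apriori} and \eqref{gron}, inductively in $j$, we have $H(\PP_t|\psi_t)\le CN^{d-\gamma_0}$. With \eqref{conc1} for $\psi_t$ and for $\nu_t$, this gives the hypothesis of Lemma \ref{response}.

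We check that $\lambda_j$ is admissible. The function being minimized is convex. In the norm of $\ell^2(\T_N)$, its gradient at zero is at most $C\sqrt{H_j}$ by \eqref{conc1}, and its Hessian is uniformly positive on $\{\|\lambda\|_\infty\le1\}$ by \eqref{dob}. Hence the minimizer exists, and
\[
\|\lambda_j\|_{C^1}\le C(n')^{d/2+1}N^{-d/2}\sqrt{H_j}\le CN^{-\gamma_0/4}\le N^{-\delta}.
\]
By minimality, $\PP_{t_j}$ and $\psi_{t_j}$ give the same mean to all Fourier modes $|k|\le n'$.

Let $t_j\le t<t_{j+1}$ and $|k|\le n$. Let $G$ solve
\begin{equation}\label{back}
(\partial_u+\mathcal A_u)G_u=0\quad(u\le t),\qquad G_t=\theta_k .
\end{equation}
By energy estimates in Sobolev spaces, $\|G\|\le Cn^C$, and $G_{t_j}$ is uniformly within $Cn^C/n'$ of a trigonometric polynomial of degree $n'$. For this $G$ we have $\EE Z_{t_j,t}=[\EE\la\eta(u),G_u\ra]_{u=t_j}^t$. By the second bound in \eqref{resid}, $Z^\psi_{t_j,t}=[E_{\psi_u}\la\eta,G_u\ra]_{u=t_j}^t+O(\|G\|)$. We apply \eqref{intresp} with $Q=\PP$, and \eqref{conc1} at time $t_j$. Summing over $k$, we get
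\[
\mathfrak m_t^2\le Cn^C\big((n')^{-2}+N^{-\gamma_0}\big)(H_j+1)\le N^{-\delta}(H_j+1).
\]

Now \eqref{contr} gives $H_{j+1}\le CN^{-\delta}H_j+CN^{C\delta}(1+\EE\cV)$. Therefore $H(\PP_t|\psi_t)\le CN^{C\delta}(1+\EE\cV)$ for $t\ge t_{n_0}$, and by \eqref{conc1} the same bound holds for $\mathfrak m_t^2$. For a general event $B$, we start from $H(Q_{t_{n_0}}|\psi_{t_{n_0}})\le CN^d$ and apply \eqref{contr} another $n_0$ times. This takes less than half of the window, and \eqref{gron} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bg}]
Suppose first that $h_B\le N^{d-\gamma_0}$. By Lemma \ref{apriori} and \eqref{conc2}, $\EE\cV+E_Q\cV\le CN^{d-\gamma_0}$. Cut $[0,t]$ into $O(N^{2\delta})$ pieces, each contained in an interval of Lemma \ref{fit}. On each piece, apply \eqref{intresp} to $Q$ and to $\PP$. The numbers $Z^\psi$ cancel, and we obtain
\begin{equation}\label{almost}
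|E_Q\cY_t(G)|\le CN^{-\gamma_0/3}\|G\|\,\big(h_B+\EE\cV+E_Q\cV\big)^{1/2}.
\end{equation}

Take $G$ as in \eqref{back}, so that $X_t(\theta_k)=X_0(G_0)+M_t(G)+\cY_t(G)$. By \eqref{conc1}, Lemma \ref{apriori} and \eqref{almost},
\[
\big(E_QX_t(\theta_k)\big)^2\le Cn^C\big(h_B+N^{-2\gamma_0/3}(\EE\cV+E_Q\cV)\big).
\]
This also holds when $h_B>N^{d-\gamma_0}$, because then Lemma \ref{apriori} and \eqref{conc1} bound the left side by $Ch_B$.

Partition an arbitrary event $B$ into events $B_i$ according to the integer part of $X_t(\theta_k)$. There are $O(N^{d/2})$ of them, so $\sum_iQ[B_i]\,h_{B_i}\le h_B+C\log N$. Averaging the last inequality over $i$ shows that it holds with $E_Q[X_t(\theta_k)^2]$ on the left. We sum over $k$ and integrate over $t$. For small $\delta$, this gives
\[
E_Q\cV\le Cn^Ch_B+\tfrac14(\EE\cV+E_Q\cV).
\]
Taking first $Q=\PP$, and then a general $Q$, we get $\EE\cV+E_Q\cV\le Cn^Ch_B$.

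Put $\gamma=\gamma_0/4$. We insert this bound in \eqref{almost} when $h_B\le N^{d-\gamma_0}$, and use Lemma \ref{apriori} otherwise. For all events with $h_B\le N^d$ and for $\|G\|\le1$, the result is
\[
|E_Q\cY_t(G)|\le C\big(N^{-\gamma}\sqrt{h_B}+N^{-d/2}h_B\big).
\]
Let $B=\{\pm\cY_t(G)>C(N^{-\gamma}\sqrt h+N^{-d/2}h)\}$, with the same $C$. If $\PP[B]>e^{1-h}$, then $h_B<h$, which contradicts the last display. This proves \eqref{bg1}. The bound \eqref{bg2} follows from Lemma \ref{apriori} in the same way.
\end{proof}

\section{Upper and Lower Bounds}\label{s6}

Put $\kappa=a_N/N^{d/2}$, so that the speed in Theorem \ref{mdp} is $\kappa^2\ll N^d$. Using time independent test functions, we regard $M$ and $\cY$ as processes in $\mathscr M'=H^{-\alpha+2}(\T^d)$. By definition,
\begin{equation}\label{spde}
X_t=X_0+\int_0^t\mathcal A_s^*X_s\,ds+Y_t,\qquad Y=M+\cY .
\end{equation}
By Duhamel's formula for $X-Y$, the solution of \eqref{spde} is a continuous function of $(X_0,Y)\in\mathscr M'\times D([0,T],\mathscr M')$ with values in $D([0,T],\mathscr M)$.

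\begin{lemma}\label{rest}
For $(\log N)^2\le h\le N^d$,
\[
\PP\Big[\sup_{t\le T}\|\cY_t\|_{\mathscr M'}>C\big(N^{-\gamma}\sqrt h+N^{-d/2}h\big)\Big]\le e^{-h/2}.
\]
\end{lemma}

\begin{proof}
Since $\alpha-2>d/2+4$, it suffices to bound $\sup_{t,k}\la k\ra^{-4}|\cY_t(\theta_k)|$. By \eqref{defZ}, $|\cY_t(\theta_k)|\le N^C\la k\ra^3$, so only polynomially many $k$ matter. Apply \eqref{bg1} to these $k$ on a time grid of mesh $N^{-C}$. Outside an event of probability $N^Ce^{-h}$, there are at most $h$ jumps between consecutive grid points. Then, by \eqref{defZ}, $\cY(\theta_k)$ varies by at most $C\la k\ra^3N^{-d/2}h$ between them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mdp}]
Take $h=\max\{(\log N)^2,L\kappa^2\}$ in Lemma \ref{rest}, with $L$ arbitrarily large. This shows that $\cY/\kappa$ is super-exponentially small at speed $\kappa^2$. It therefore suffices to study $(X_0,M)/\kappa$.

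We first prove exponential tightness. By \eqref{bg2} and the deterministic bound $\la M(G)\ra_T\le CR^2\|G\|^2$, we have $\la M(\theta_k)\ra_T\le C\la k\ra^7$ for all $k$, outside an event of probability $e^{-N^d/2}$. Bernstein's inequality for martingales, and Hoeffding's inequality for $X_0$, give for $1\le a\le N^{d/2}$
\begin{equation}\label{modes}
\PP\Big[\sup_{t,k}\ \la k\ra^{-4}\big(|X_0(\theta_k)|+|M_t(\theta_k)|\big)>a\Big]\le Ce^{-ca^2}.
\end{equation}
The sets defined by such bounds on the coefficients are compact in $\mathscr M'$. Now fix $k$ and a time grid of mesh $\varepsilon$. By \eqref{bg2}, outside an event of probability $e^{-c_\varepsilon N^d}$ the bracket of $M(\theta_k)$ increases by at most $C_k\varepsilon$ in each grid interval. Hence, for fixed $a>0$,
\begin{equation}\label{modulus}
\PP\Big[\sup_{|t-s|\le\varepsilon}|M_t(\theta_k)-M_s(\theta_k)|>a\kappa\Big]\le C\varepsilon^{-1}e^{-c_ka^2\kappa^2/\varepsilon}+e^{-c_\varepsilon N^d}.
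\end{equation}
So $(X_0,M)/\kappa$ is exponentially tight, and asymptotically continuous on the exponential scale.

Next fix finitely many modes, and stop $M$ when one of their brackets reaches a large constant. This changes $M$ only with probability $e^{-cN^d}$. Let $G$ be a step function of time with values in the span of these modes, and let $M'=\int_0^TdM_t(G_t)$ for the stopped martingale. Since $\kappa$ times the jumps tends to zero, the exponential martingale has terminal value
\[
\exp\Big\{\kappa M'-\frac{\kappa^2}2(1+o(1))\la M'\ra\Big\}.
\]
Its mean given $\eta(0)$ is one. By \eqref{bg2}, $\la M'\ra$ is within $\varepsilon$ of $\Sigma_T(G)$ outside an event of probability $e^{-c_\varepsilon N^d}$. By the Cauchy--Schwarz inequality, this event contributes at most $e^{C\kappa^2-c_\varepsilon N^d/2}$ to the expectations in question. Since $\nu_0$ is a product measure, it follows that for smooth $F$,
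\begin{equation}\label{laplace}
\lim_{N\to\infty}\frac1{\kappa^2}\log\EE\exp\{\kappa X_0(F)+\kappa M'\}=\frac12\int\chi(\rho_0)F^2du+\frac12\Sigma_T(G).
\end{equation}

The G\"artner--Ellis theorem \cite{DZ} gives the upper and lower bounds for finite dimensional marginals. With exponential tightness \cite[Chapter 4]{FK}, they extend to $(X_0,M)/\kappa$. The good rate function at $(\mu_0,Y)$ is infinite unless $Y_0=0$, and otherwise equals
\[
I_{ini}(\mu_0)+\sup_G\Big\{\int_0^TdY_t(G_t)-\frac12\Sigma_T(G)\Big\}.
\]
By the Riesz representation theorem, the supremum is finite exactly when $Y_t=\int_0^t\nabla\cdot j_s\,ds$ for a square integrable $j$. Its value does not change if step functions are replaced by smooth functions, with the integral read as $Y_T(G_T)-\int_0^TY_t(\partial_tG_t)dt$. If $\mu$ solves \eqref{spde} with data $(\mu_0,Y)$, then $\mu$ determines these data, and the last expression equals $\ell_T(\mu,G)$. The contraction principle completes the proof.
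\end{proof}

\begin{proof}[Proof of Theorem \ref{clt}]
Take $\kappa=1$. By Lemma \ref{rest}, $\cY\to0$ in probability. The bounds \eqref{modes} and \eqref{modulus} show that $(X_0,M)$ is tight, with continuous limit points. The convergence \eqref{laplace} of Laplace transforms identifies the limit as a white noise of variance $\chi(\rho_0)$ and an independent Gaussian martingale with bracket $\Sigma$. We conclude by the continuity of the solution of \eqref{spde}.
\end{proof}

\appendix
\section{Appendix}

\subsection{Lemma \ref{fd}}

\begin{proof}[Proof of Lemma \ref{fd}]
We first establish two more properties of the functions of Lemma \ref{cell}, for $|\xi|\le C$.

\smallskip\noindent\emph{Dependence on $\rho$ in $L^2$.} Write $\rho=\sin^2\omega$. In the orthonormal basis at density $\rho$, multiplication by a function $F$ of $n$ sites has the matrix $O^{\otimes n}\,{\rm diag}(F)\,(O^{-1})^{\otimes n}$, where $O$ is a rotation by the angle $\omega$. So its $\omega$-derivatives of order $i$ have norm at most $(2n)^i\|F\|_\infty$. The coefficient vectors of $(\partial_bf)$ and $(\partial_bv)$ solve uniformly elliptic problems, with matrix $\hat c^\rho$, in spaces of gradients that do not depend on $\rho$. Hence $|\Lambda|^{-1/2}\hat J$ is bounded in $C^2([0,\pi/2];\ell^2)$, uniformly in $\ell$. By \eqref{cellid} and interpolation, there is $\gamma_2>0$ such that for all $\omega$,
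\begin{equation}\label{C1}
|\Lambda|^{-1/2}\big(\|\hat J\|+\|\partial_\omega\hat J\|\big)\le C\ell^{-\gamma_2}.
\end{equation}

\smallskip\noindent\emph{Uniform bounds.} The function $v$ solves a Poisson equation for the exchange dynamics on $\Lambda^*$. This dynamics has spectral gap at least $\ell^{-C}$ and at most $2^{C\ell^d}$ states. So it mixes in time $\ell^C$, and $\|\partial_bv\|_\infty\le\ell^C$.

The function $f$ solves a Poisson equation for the Markov generator $f\mapsto E_\rho[\cL f\,|\,\eta_{\Lambda^-}]$, whose rates are polynomials in $\rho$. We have $\|D_xf\|_2\le\|D_yf\|_2+\|\partial_bf\|_2$, and $D_yf=0$ outside $\Lambda^-$. So the gap of this generator is at least $\ell^{-C}$, uniformly in $\rho$. For any fixed $C_2$, it therefore mixes in time $\ell^C$ when $\chi(\rho)\ge\ell^{-C_2}$.

At $\rho=0$, for each particle number, the chain is symmetric and is killed when a particle leaves, with principal eigenvalue at least $\ell^{-C}$. So it empties in time $\ell^C$ with probability at least $3/4$. By coupling, it does so with probability at least $1/2$ for $\rho\le2\ell^{-C_2}$, if $C_2$ is large. The same argument applies to holes near $\rho=1$. The mixing time is thus at most $\ell^C$ for all $\rho\in[0,1]$.

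Normalize $f$ to vanish on the empty configuration, and differentiate the Poisson equations in $\rho$. We find that $f$, $J_b$ and their first three $\rho$-derivatives are bounded by $\ell^C$. We extend them smoothly beyond $[0,1]$, and likewise $\Phi$.

\smallskip\noindent\emph{The construction.} Take $\ell\asymp R^{1/C_3}$ with $C_3$ large. Let $U$ be the centered cube of side $R$, and $\xi_w=\nabla G(w/N)$. Define
\[
\phi^G=\la\eta,G\ra+\frac1{N|\Lambda|}\sum_w\tau_wf_{\rho,\xi_w}\Big|_{\rho=m_w}.
\]
Let $m^b_w$ be the value of $m_w$ when exactly one endpoint of $b\subset w+U$ is occupied. Then
\[
N\partial_b\phi^G=\avg_{w\in x-\Lambda}\big[(\xi_w)_b+\partial_b\tau_wf_{\rho,\xi_w}\big]_{\rho=m^b_w}+\varepsilon_b .
\]
Here $\varepsilon_b$ is a constant $O(\ell/N)$ plus the terms for which $b$ crosses the boundary of $w+U$. There are $O(R^{d-1})$ of these, and each is $|U|^{-1}$ times a difference quotient in $\rho$.

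Move the sites of $w+U$ by $e_a$ one at a time, starting from the front. This gives
\[
\Phi(m_{w+e_a})-\Phi(m_w)=-\frac1{|U|}\sum_{b=(x,x+e_a):\,x\in w+U}\zeta_b\,\tilde\DD(m_{w,b}).
\]
Here $\tilde\DD(m)=|U|(\Phi(m+1/|U|)-\Phi(m))$, and $|U|m_{w,b}$ counts the particles in a set of $|U|-1$ sites disjoint from $b$. Put $(g_w)_{aa'}=N(\xi_w-\xi_{w-e_a})\cdot e_{a'}$. By summation by parts and \eqref{cellid} at $\rho=m_w$, property (b) holds with
\[
J_b=c_b\varepsilon_b+\avg_{w\in x-\Lambda}\big[\tau_wJ_{b-w,\rho,\xi_w}+(\DD(\rho)\xi_w)_b\big]_{\rho=m^b_w}-\avg_{w\in x-U}\big(\tilde\DD(m_{w,b})\xi_w\big)_b .
\]
Property (a) is clear.

The functions $J_b$ and $N\partial_b\phi^G$ are linear combinations, with bounded total mass, of functions $F'(\eta,m)$. Each $F'$ depends on $\ell^C$ sites and has $C^2$ norm at most $\ell^C$ in $m$, and $m$ is, up to $O(1/|U|)$, an empirical density over $|U|-O(1)$ sites. Replacing $m$ by $\rho$ costs $\ell^C|U|^{-1/2}$ in $L^2$ at density $\rho$. Using $\frac d{d\rho}E_\rho=\sum_zE_\rho D_z$, it changes the $\rho$-derivative of $E_\rho[F'F]$ by at most $\ell^C|U|^{-1/2}n\|F\|_\infty$. We also replace each $\xi_w$ by $\xi_x$. All these errors, and the contribution of $\varepsilon_b$, are $O(R^{-1/4})$ for large $C_3$.

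After these replacements, $J_b$ becomes $\bar J=\avg_{w\in x-\Lambda}\tau_wJ_{b-w,\rho,\xi_x}$, whose coefficient vector satisfies the bound in \eqref{C1} by Jensen's inequality. We may assume that $F$ does not depend on $\eta_x,\eta_y$. Then $E_\rho[\eta_x(1-\eta_y)\bar JF]$ is $\chi(\rho)$ times the inner product of the coefficient vectors of $\bar J$ and $F$. Since $\frac d{d\rho}=(2\sqrt{\chi(\rho)})^{-1}\partial_\omega$, property (c) follows.

Finally, $E_\rho\Gamma_x$ becomes $2\chi(\rho)$ times the functional in \eqref{defD} evaluated at $f/|\Lambda|$. This functional is at least $\xi_x\cdot\DD\xi_x$, and by Jensen's inequality it is at most $\xi_x\cdot\DD_\ell\xi_x$. Theorem \ref{fgw} gives (d).
\end{proof}

\subsection{Lemma \ref{lsi}}

\begin{proof}[Proof of Lemma \ref{lsi}]
We reveal the sites in a random order, as in the localization schemes of \cite{CE}. Write $H=H(\mu|\psi)$, $f=\mu/\psi$, $\bar\eta=\eta-E_\psi\eta$ and $\varepsilon=N^{-\delta/2}$. Cut $\T_N$ into $n_*=O(N^{2\delta d})$ boxes $W$ with sides of order $l=N^{1-2\delta}$.

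For $z,z'$ in the same box, let $\eta^{zz'}$ be obtained by exchanging the two sites, and put
\[
\cD_{zz'}=E_\psi\big(\sqrt{f(\eta^{zz'})}-\sqrt{f(\eta)}\big)^2,\qquad F_{zz'}=\eta_z(1-\eta_{z'})\Big(1-\frac{\psi(\eta^{zz'})}{\psi(\eta)}\Big).
\]
By (R2), $\log\psi$ changes by $O(N^{-\delta})$ along any $Cl$ exchanges. So $|F_{zz'}|\le C\varepsilon$, and the usual path argument gives
\begin{equation}\label{path}
\sum_W\frac1{|W|}\sum_{z,z'\in W}\cD_{zz'}\le Cl^2N^{-2}\cD(\mu|\psi)=CN^{-4\delta}\cD(\mu|\psi).
\end{equation}

Let $V$ contain each site independently with probability $s$, and let $\eta_V$ be drawn from $\mu$. We write $\mathbf E$ for the expectation over both. Let $\mu'$ and $\psi'$ be the two measures conditioned on $\eta_V$, and put $\Delta_z=(E_{\mu'}-E_{\psi'})\eta_z$. By (R1), the conditional one-site probabilities of $\psi$ are bounded away from zero. The chain rule for entropy therefore gives
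\begin{equation}\label{chain}
H\le C+C\int_0^{1-N^{-d}}\mathbf E\sum_{z\notin V}\Delta_z^2\ \frac{ds}{1-s}.
\end{equation}
Let $W'=W\setminus V$, and let $\Delta_W$ be the average of $\Delta$ over $W'$. Boxes with $W'=\emptyset$ are omitted. We estimate $\Delta-\Delta_W$ and $\Delta_W$ separately.

As in \eqref{ibp}, for $z,z'\in W'$ we have $\Delta_z-\Delta_{z'}=(E_{\mu'}-E_{\psi'})F_{zz'}+e_{zz'}$, where the mean of $e_{zz'}^2$ given $V$ is at most $C\cD_{zz'}$. Also $\mathbf E[\one\{z,z'\in W'\}/|W'|]\le C(1-s)/|W|$ for $z\ne z'$. By (R1), the matrix $\avg_{z'\in W'}\|D_wF_{zz'}\|_\infty$, indexed by $z$ and $w$, has row and column sums $O(\varepsilon)$. So \eqref{conc1} for $\psi'$ gives
\[
\sum_{z\notin V}\Big((E_{\mu'}-E_{\psi'})\avg_{z'\in W'}F_{zz'}\Big)^2\le C\varepsilon^2H(\mu'|\psi').
\]
Since $\mathbf EH(\mu'|\psi')\le H$, we conclude from \eqref{path} that
\[
\mathbf E\sum_W\sum_{z\in W'}(\Delta_z-\Delta_W)^2\le C(1-s)N^{-4\delta}\cD(\mu|\psi)+C\varepsilon^2H .
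\]

Next, $|W'|^{1/2}\Delta_W=(E_{\mu'}-E_{\psi'})S_W$, where $S_W=|W'|^{-1/2}\sum_{z\in W'}\bar\eta_z$. By \eqref{dob} and \eqref{conc2}, $\mathbf E\sum_W(E_{\psi'}S_W)^2\le C\varepsilon^2(H+n_*)$. Let $\mathsf P$ be the projection of $\ell^2(\T_N)$ on the functions that are constant on boxes. By Jensen's inequality and the variance bound for sampling without replacement,
\[
\mathbf E\sum_W(E_{\mu'}S_W)^2\le(1-s)E_\mu\|\mathsf P\bar\eta\|^2+n_* .
\]
Inserting these bounds in \eqref{chain}, we get
\[
H\le CN^{-4\delta}\cD(\mu|\psi)+CE_\mu\|\mathsf P\bar\eta\|^2+C(\varepsilon^2H+n_*)\log N .
\]

If $g=\mathsf Pg$, then $\|g-g(\cdot+v)\|^2\le C(|v|/l)\|g\|^2$. Averaging over $|v|\le N/n$ gives $\|(1-\mathsf P_n)\mathsf P\|^2\le CN^{-\delta}$. By \eqref{conc2}, $E_\mu\|\mathsf P(1-\mathsf P_n)\bar\eta\|^2\le CN^{-\delta}(H+n_*)$. Hence we may replace $\mathsf P$ by $\mathsf P_n$. The multiples of $H$ on the right are absorbed into the left side, and $n_*\log N\le n^d$.
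\end{proof}

\end{document}
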